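# The sharp growth rate of volume under geodesic drilling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Drilling a simple closed geodesic of length $L$ from a finite-volume hyperbolic 3-manifold increases the volume by at most $C(e^{L/3}-1)$, with $C$ universal. For every $L$ this is optimal up to the constant. In particular, the linear bound conjectured by Bridgeman fails for every choice of constant, even among closed manifolds of volume less than $3.67$.

## 1. Introduction

All manifolds are orientable. Let $M$ be a finite-volume hyperbolic 3-manifold and $\gamma\subset M$ a simple closed geodesic of length $L$. Then $M\setminus\gamma$ is hyperbolic (see [A1]). Put
$$\Delta(M,\gamma)=\operatorname{vol}(M\setminus\gamma)-\operatorname{vol}(M).$$

Bridgeman [B] proved $\Delta\le\pi L$ for a family of drillings coming from right-angled ideal polyhedra, and conjectured it in general. The best later results are as follows; $R$ denotes the radius of an embedded tube about $\gamma$.

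- Hodgson and Kerckhoff [HK] proved the conjecture for sufficiently short geodesics.
- Agol [A1] gave numerical evidence that the constant $\pi$ fails. He, and then Agol–Storm–Thurston [AST], proved bounds of the form $\operatorname{vol}(M\setminus\gamma)\le f(R)\operatorname{vol}(M)+g(R)L$.
- Viaggi [V] proved in 2026 that $\Delta\le CL/R$ for $R<1$. He records the existence of a linear bound for long geodesics as open.

The general bounds degenerate as $R\to0$. I know of no earlier bound in terms of $L$ alone that holds for long geodesics. We determine the optimal such bound up to a constant factor.

**Theorem.** *There is a universal constant $C$ with the following properties.*

**(A)** *Every simple closed geodesic $\gamma$ of length $L$ in a finite-volume hyperbolic 3-manifold $M$ satisfies*
$$\Delta(M,\gamma)\le C\,(e^{L/3}-1).$$

**(B)** *For every $L>0$ there are a closed hyperbolic $M$ of volume less than $3.67$ and a simple closed geodesic $\gamma\subset M$ of length at most $L$ with*
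$$\Delta(M,\gamma)\ge C^{-1}(e^{L/3}-1).$$

Thus a bound by length alone, which Bridgeman obtained for one family, holds for all geodesics, but no linear or polynomial bound does. We do not compute $C$, and we do not change the constant $\pi$ for Bridgeman's family.

The exponent arises as follows. A geodesic crossing a deep Margulis tube has two strands. Their relative position traces a convex curve, of length up to about $t=e^{L/2}$, in $\mathbb R^2\setminus\mathbb Z^2$. The resulting braid has complexity up to about $t^{2/3}$, with the same exponent as in Jarník's theorem on lattice points of convex curves [J].

The proof borrows several ideas: Thurston's smearing [T1], the relation between volume, pants moves and short curves [Br, A3], cutting a circle bundle along a curve diagram [CR], and the cusp-area bound for pleated surfaces [A2].

## 2. Preliminaries

Implied constants are universal unless stated otherwise. Besides Thurston's hyperbolization and Dehn filling theorems, we use the following results.

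**(F1)** [T1, S] The simplicial volume $\|X\|$ of a 3-manifold with empty or toral boundary equals $\operatorname{vol}(X)/v_3$ if $X$ is hyperbolic, and vanishes if $X$ is Seifert fibered. It is subadditive under gluing along tori, and additive along incompressible tori. In particular, drilling does not decrease it.

**(F2)** [HK, §6] There is $L_0>0$ such that $\Delta\le\pi L$ whenever $M$ is closed and $L\le L_0$.

**(F3)** [FKP, Theorem 1.1] Filling slopes of length at least $\ell>2\pi$, measured on disjoint cusp neighborhoods, multiplies volume by at least $(1-4\pi^2/\ell^2)^{3/2}$.

**(F4)** [T2] For an acylindrical pared manifold, the discrete faithful representations that are parabolic on the paring locus form a compact set modulo conjugacy.

**(F5)** [M1, §3; M2, §6] Fix a surface $S$ and a sufficiently large $B$. For every discrete faithful representation $\pi_1S\to\mathrm{PSL}_2\mathbb C$ that is parabolic on the punctures, the simple curves of translation length at most $B$ form a $K$-quasiconvex subset of the curve graph, with $K=K(S,B)$.

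### A geodesic in a tube

On a tube $V$ minus its core, use coordinates $(\rho,\eta)$ with $\eta=h+i\theta$ and metric $d\rho^2+\cosh^2\!\rho\,dh^2+\sinh^2\!\rho\,d\theta^2$. Here $\eta\in\mathbb C/\Lambda(\mathbb Z^2)$ for a real-linear isomorphism $\Lambda:\mathbb R^2\to\mathbb C$. Write $(x,y)=\Lambda^{-1}\eta$.

Consider a geodesic crossing $V$, whose distance to the core has its minimum $\rho_0>0$ at time $0$. In the hyperboloid coordinates $(\cosh\rho\cosh h,\cosh\rho\sinh h,\sinh\rho\cos\theta,\sinh\rho\sin\theta)$ we may write it as
$$\cosh s\,(\cosh\rho_0,0,\sinh\rho_0,0)+\sinh s\,(0,\cos\psi,0,\sin\psi).$$
The points at times $\pm s$ have the same $\rho$. With $r=\tanh s$, their $\eta$-coordinates differ by
$$\eta_{a,b}(r)=2\operatorname{artanh}(ar)+2i\arctan(br),\qquad a=\frac{\cos\psi}{\cosh\rho_0},\quad b=\frac{\sin\psi}{\sinh\rho_0}.$$
The map $(a,b)\mapsto\eta_{a,b}(1)$ is a diffeomorphism from $(-1,1)\times\mathbb R$ onto the strip $|\operatorname{Im}\eta|<\pi$. For $\eta=\eta_{a,b}(r)$ with $r>0$,
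$$\sinh(\eta/2)\in\mathbb R_{>0}\,(a+ib),\qquad \coth(\eta/2)=\frac{1+iabr^2}{(a+ib)r}.\tag{1}$$

We call $Q(r)=\Lambda^{-1}\eta_{a,b}(r)$ the *position curve* of the arc. It is convex and turns through less than $\pi$, because the slope $b(1-a^2r^2)/(a(1+b^2r^2))$ of $\eta_{a,b}$ is monotone. The arc is simple exactly when $Q(r)\notin\mathbb Z^2$ for $r>0$.

In that case each level torus that meets the arc twice is, after a translation, the twice-punctured torus
$$S_Q=(\mathbb R^2/\mathbb Z^2)\setminus\{p,q\},\qquad p=0,\quad q=Q.$$
These surfaces are identified with one another by pushing $q$ along the position curve. A *lattice line* is a line containing at least two points of $\mathbb Z^2$.

## 3. The upper bound

### 3.1 Blocks

A *block* is a compact oriented 3-manifold $Y$ with a union $F\subset\partial Y$ of disjoint pairs of pants, such that the rest $\mathcal A$ of the boundary consists of annuli and tori.

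We use real alternating chains. Let $\|Y,F\|$ be the infimum of the $\ell^1$-norms of relative fundamental cycles whose boundary, modulo chains in $\mathcal A$, is given on each component of $F$ by a triangulation with at most 100 triangles.

A pair of pants has finitely many such triangulations up to isotopy. So any two differ, modulo the boundary, by the boundary of a chain of bounded norm. Hence, if a manifold $X$ with toral boundary is glued from blocks along $f$ pairs of pants, then
$$\|X\|\le\sum_i\|Y_i,F_i\|+O(f).\tag{2}$$
The blocks called *standard* below belong to a fixed finite list of homeomorphism types, so each contributes $O(1)$.

**Lemma 1.** *Let $M$ be closed and hyperbolic. Let $G$ be an embedded graph in its $\epsilon$-thick part, made of $k$ geodesic segments of length at most $1$, with vertices of valence 2 or 3. Let $Z$ be its exterior, and $F$ the pants surrounding the trivalent vertices. Then*
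$$\|Z,F\|\le\|M\|+O_\epsilon(k^4).$$

*Proof.* We start with the discrete form of Thurston's smearing. Let $\Theta$ be a regular simplex of large circumradius $R$. Give $\pi_1M\backslash\operatorname{Isom}\mathbb H^3$ the Haar measure of mass $\operatorname{vol}M$. Choose an invariant, locally finite Borel partition of $\mathbb H^3$ with mesh much smaller than $e^{-R}$, and equivariantly choose a point in each piece.

Move the vertices of $g\Theta$ to the chosen points and integrate over $g$, with the orientation sign. Reflection in the faces of $\Theta$ shows that the resulting finite chain is a cycle. Dividing by a number close to $v_3$ gives a straight fundamental cycle $\sum a_\sigma\sigma$ with $\sum|a_\sigma|\le\|M\|+1$. Perturb $G$ slightly to make it transverse to this cycle.

Let $n_\sigma$ be the number of lifted segments of $G$ that meet a lift of $\sigma$. The part $\Theta_j$ of $\Theta$ at distance between $j$ and $j+1$ from its center lies within $O(e^{-j})$ of four segments of bounded length. So its $2e^{-j}$-neighborhood has volume $O(e^{-2j})$. The graph has an $e^{-j}$-net of $O(ke^j)$ points. Hence the set of $g$ for which $g\Theta_j$ comes within $e^{-j}$ of the lifted graph has measure $O(ke^{-j})$.

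A unit ball meets $O_\epsilon(k)$ lifted segments. So if $j$ is the largest such index for $g$, the corresponding simplex has $n_\sigma=O_\epsilon(k(j+1))$. Therefore
$$\sum|a_\sigma|\,n_\sigma^3=O_\epsilon\Big(\sum_j ke^{-j}\,k^3(j+1)^3\Big)=O_\epsilon(k^4).\tag{3}$$

Around each trivalent vertex delete a tiny tetrahedron that misses all 2-faces of the cycle. Let $\mathcal N$ be a thin regular neighborhood of the rest of $G$, meeting the boundary of each tiny tetrahedron in three triangular holes. Triangulate the resulting pants.

In each 2-face of the cycle, cut tiny triangular holes inside $\mathcal N$ around its intersections with $G$, and triangulate the remainder without further vertices. Make this choice once for each singular 2-simplex. Faces that miss $G$ are unchanged.

If $n_\sigma>0$, delete from $\sigma$ the tiny tetrahedra and a polyhedral neighborhood of $G$ with $O(n_\sigma)$ faces, thinner than $\mathcal N$ and all the holes. Cut the remainder by $O(n_\sigma)$ planes, so that all the triangles already chosen are unions of cells, and subdivide barycentrically. This gives $O(n_\sigma^3)$ simplices. The usual coning homotopy between a triangle and its subdivision adds $O(n_\sigma^3)$ more, and makes the boundary equal to the chosen triangulations modulo chains in $\mathcal N\setminus G$.

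Replace each such $\sigma$ by this chain, and retract $\mathcal N\setminus G$ onto $\mathcal A$. The 2-faces still cancel. Each pair of pants has total coefficient one, since the original cycle has degree one. Now apply (3). ∎

**Lemma 2.** *Let $V$ be a tube containing one generic simple geodesic arc, whose position curve has length at most $t$, where $t\ge1$. Take as pants two disjoint annuli in $\partial V$ parallel to $(0,1)$, each punctured by one end of the arc. After a link is drilled, the exterior of the arc splits along pants into $O(t^{2/3})$ standard blocks.*

*Proof.* For a primitive vector $v$, and $Q$ on no lattice line of direction $v$, let $P(v,Q)$ be the pants decomposition of $S_Q$ by two straight curves of direction $v$ that separate the punctures. Consider two kinds of move:

- $Q$ crosses a lattice line of direction $v$;
- $Q$ stays fixed and $v$ is replaced by $v'$, with $|\det(v,v')|$ universally bounded.

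By $\mathrm{SL}_2\mathbb Z$-equivariance, the pairs $(P,P')$ related by such a move have finitely many homeomorphism types. So $S_Q\times[0,1]$, with its two ends cut into pants by $P$ and $P'$, is a standard block.

Cut the position curve into $O(t^{2/3})$ pieces, each of length at most $t^{1/3}$ and turning at most $t^{-2/3}$. By Minkowski's theorem there is a primitive $v_i\in\mathbb Z^2$ whose components parallel and perpendicular to the initial tangent of the $i$th piece are at most $t^{1/3}$ and $t^{-1/3}$ in absolute value.

Then $\det(v_i,Q)$ varies by at most 2 on that piece. By convexity, the piece crosses lattice lines of direction $v_i$ only $O(1)$ times. Also $\det(v_i,v_{i+1})=O(1)$. Finally, the Euclidean algorithm joins the last $v_i$ to $(0,1)$ in $O(\log 2t)$ steps of determinant $\pm1$. In total there are $O(t^{2/3})$ moves.

Drill the successive pants decompositions on successive level tori, and drill the core. The innermost piece is also standard. It is $T^2\times I$ minus an arc parallel to a short boundary segment, which crosses the first pants decomposition once. ∎

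### 3.2 Proof of Theorem A

We may assume that $M$ is closed. Indeed, in long Dehn fillings of a cusped $M$ the geodesic stays simple, and its length and both volumes converge. By (F2) we may assume $L\ge L_0$. It then suffices to prove $\Delta=O(e^{L/3})$.

**Step 1: tubes.** Fix a small Margulis constant, less than $L_0$. Consider the Margulis tubes $V$ of radius $R>3$ that meet $\gamma$, shrunk slightly so that $\gamma$ is transverse to their boundaries. The geodesic $\gamma$ is not a core. Let $V^-\subset V$ be the tube of radius $R-1$. The part of $\gamma$ outside these tubes, and the outer collars of width 2 in them, lie in the $\epsilon$-thick part for a universal $\epsilon$. If there are no such tubes, Lemma 1 with $G=\gamma$ finishes the proof.

The geodesic meets the tubes in $m=O(L)$ arcs. This is because lifted tubes are disjoint and convex, and contain a unit ball tangent at each boundary point, so a unit segment meets $O(1)$ of them. Perturb these arcs to generic geodesic chords, keeping the knot type. Each consists of two *strands*, on which $\rho$ is monotone.

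On each flat torus $\partial V$ choose a reduced basis with $(0,1)$ shortest. Its length is comparable to the Margulis constant, so it is not the meridian. The $y$-circles are thus the fibers of a Seifert fibration of $V$, and are nontrivial in $\pi_1M$. Lengths in the $(x,y)$-plane are at most a constant times flat lengths on $\partial V$.

Radial projection to $\partial V$ from depth $d$ expands lengths by $O(e^d)$, except in the $\theta$-direction where $\rho<1$. There $\theta$ varies by at most $\pi/2$ along a strand, which contributes $O(e^R)$. It follows that:

$(*)$ A strand of length $\ell$ has $(x,y)$-length $O(e^\ell)$. Its part of depth at most $d$ has $(x,y)$-length $O(Le^d)$.

**Step 2: a graph in the thick part.** Join each endpoint of an arc on $\partial V$ to $\partial V^-$ by a nearly radial geodesic segment. Choose these segments disjoint, and so that the fibers through their inner endpoints are $\gtrsim1/m$ apart. They form a braid.

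Insert this braid and its inverse into $\gamma$. After this isotopy, $\gamma$ meets $V\setminus V^-$ in the chosen segments. It meets $V^-$ in the mirror image of the braid followed by the original arcs, with only the coordinate $\rho$ rescaled. We keep the original values of $\rho$ when describing those arcs.

Let $G$ consist of the part of $\gamma$ outside the tubes $V^-$, together with the $2m$ fibers through its endpoints. Each fiber can be straightened, by an isotopy inside $V^-$, to an inscribed polygon with $O(m)$ sides. So Lemma 1 applies to $G$ with $k=O(L^2)$.

**Step 3: the inner pieces.** Let $L_V$ be the length of the longest arc in $V$. Every other arc in $V$ has length at most $L/2$, and hence depth at most $L/4$. Choose a generic concentric tube $V^*$ that misses these other arcs and whose boundary has depth at most $L/4+1$.

Project the tangle in $V^-\setminus V^*$ along the fibers to the $(x,\rho)$-annulus. Along a strand, $(dx/d\rho)^2$ is a rational function of $e^\rho$ of bounded degree, by the formulas of §2. So the difference of the $x$-coordinates of two strands has $O(1)$ intervals of monotonicity. Crossings occur when this difference is an integer. By $(*)$, the diagrams have $O(m^2Le^{L/4})$ crossings in total.

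Let $U$ be the exterior of $\gamma$ in the union of

- the circle bundles over thin neighborhoods of these diagrams, and
- those tubes $V^*$ that meet $\gamma$.

Over a transversal to an edge of a diagram lies a once-punctured annulus, which is a pair of pants. Cut $U$ along these. The piece over a crossing is $D^2\times S^1$ minus disjoint sections over two diameters. It is standard, since a fiber-preserving homeomorphism makes both sections constant. Pieces over edges are products. Lemma 2 applies to $V^*$ with $t=O(e^{L_V/2})$.

Since $\sum_V(e^{L_V/3}-1)\le e^{L/3}-1$, after further drilling $U$ is a union of
$$O(L^3e^{L/4}+e^{L/3})$$
standard blocks.

**Step 4: assembly.** Let $Y$ be the exterior of $\gamma$ in the complement of the tubes $V^-$. It meets $U$ in $2m$ pants. Put $X=Y\cup U$.

The exterior of $\gamma$ is obtained from $X$ by attaching Seifert pieces along tori, so $\|M\setminus\gamma\|\le\|X\|$. Each of those pieces contains a fiber and so lies in no ball. Hence $X$ is irreducible. It is connected and has at least two boundary tori, so its boundary is incompressible.

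The exterior $Z$ of $G$ is $Y$ together with the solid tori $V^-$, grooved along the fibers of $G$. Make the grooves slightly wider than the pants $Y\cap U$. Glue a separate copy of $U$ to $Z$ along these pants, and call the result $X'$.

Then $X'$ is $X$ with solid tori attached along fibered annuli in $\partial X$. These solid tori, together with collars of the boundary tori they meet, form a Seifert manifold. Each of its components has at least two boundary tori, and so has incompressible boundary. By (F1), $\|X'\|=\|X\|$.

Each fiber in $G$ contributes a one-holed torus to $\partial Z$. Cutting it along a meridian gives the pants of Lemma 1. Cutting it along a longitude gives the pants to which $U$ is attached. The two curves meet once, so drilling the meridian splits off one standard block. By (2), Lemma 1 and Step 3,
$$\|M\setminus\gamma\|\le\|X'\|\le\|M\|+O\big(L^8+L^3e^{L/4}+e^{L/3}\big).$$
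This proves Theorem A. ∎

## 4. The lower bound

### 4.1 The fixed outer manifold

Let $M_0$ be the Whitehead link complement, of volume $3.66\ldots$, and let $T,T'$ bound small cusp neighborhoods. Expand the first cusp until it touches itself. The geodesic $\alpha$ normal to the horospheres at a point of tangency is simple and has both ends in that cusp.

Let $E$ be the compact manifold obtained by removing the two small cusp neighborhoods and a neighborhood of $\alpha$. Let $S=T\cap E$, regarded as a twice-punctured torus.

**Lemma 3.** *$E$ is irreducible and $S$ is incompressible. Every incompressible torus in $E$ is parallel to $T'$. Every incompressible annulus with boundary in $S\cup T'$ is parallel into $\partial E$.*

*Proof.* We use repeatedly that $\alpha$ cannot be homotoped into the cusp, and that it meets every sphere an even number of times.

Irreducibility follows from that of $M_0$. A compressing curve for $S$ would bound a disc in $T$ containing one or two punctures. The first case violates parity. In the second, $\alpha$ would be homotopic into the cusp.

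Suppose a torus in $E$ is parallel to a cusp in $M_0$, or bounds a solid torus in $M_0$. The region in question misses $\alpha$, so the torus is parallel to $T'$ or compressible in $E$. Any other torus lies in a ball. It then lifts to the complement of a locally finite family of disjoint geodesics in $\mathbb H^3$. That complement has free fundamental group, by Morse theory for the distance to a point. So the torus is compressible.

An annulus whose core is nontrivial in $M_0$ is boundary-parallel there, and the parallelism misses $\alpha$. Otherwise both boundary curves bound discs in $T$. By parity these discs contain the same number of punctures, so the curves cobound an annulus in $\partial E$. The two annuli form a compressible torus that lies in no ball of $E$, and so bounds a solid torus. If the annuli were not longitudinal in it, adding a disc bounded by their core would give a lens space summand of $M_0$. So the annulus is boundary-parallel. ∎

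Thus $E$, pared along $T'$ and the annulus around $\alpha$, is acylindrical. By the annulus theorem:

$(**)$ If $g\in\pi_1E$ conjugates a nontrivial nonperipheral element of $\pi_1S$ into $\pi_1S$, then $g\in\pi_1S$.

### 4.2 The geodesics

Choose a basis of $\pi_1T=\mathbb Z^2$ in which the cusp shape $\tau_0$ has nonzero real part.

**Proposition 4.** *For each large $n$ there are infinitely many slopes $s'$ on $T'$ such that the closed filling $M=M_0((n,1),s')$ contains a simple closed geodesic $\gamma$ of length $2\log n+O(1)$ with the following properties. Here $V$ is the tube replacing the first cusp, and limits are taken as $n\to\infty$.*

1. *Outside $V$, the geodesic converges to $\alpha$, and $\partial V$ converges to $T$ compatibly with the linear coordinates. Inside $V$, the geodesic is a single arc, with position curve $Q:[0,r_V]\to\mathbb R^2$, where $r_V\to1$.*
2. *$Q/n$ converges smoothly to a curve whose curvature is nonzero for $r>0$.*
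3. *The coordinate $x$ increases strictly along $Q$. If $Q$ passes through $(1,y_1)$ and $(2,y_2)$, then $|y_2-2y_1|\to\infty$.*

*Proof.* **The deformation.** Near the complete structure, representations of $\pi_1M_0$ are parametrized holomorphically by logarithmic holonomies $(u,u')$ at the two cusps [T1, NZ]. The basis of $\pi_1T$ has logarithmic holonomies $u$ and $u\,\tau(u,u')$. The function $\tau(0,u')$ is nonconstant, since the shape of one cusp of the Whitehead link varies under filling of the other [NR, §6].

For $u'$ in a fixed small disc about $0$, solve $u(n+\tau)=2\pi i$ for $u$. The resulting functions $\tau=\tau_n(u')$ converge to $\tau(0,u')$, and
$$\Lambda(x,y)=u(x+y\tau)=2\pi i\,\frac{x+y\tau}{n+\tau}.$$
Normalize so that $(1,0)$ acts by $z\mapsto e^uz+1$, with fixed point $z_*=-1/u+O(1)$. Then $w\in\mathbb Z^2$ acts by $h_w(z)=z_*+e^{\Lambda w}(z-z_*)$.

Choose $g_0\in\pi_1M_0$ so that, in the complete structure, the line from $\infty$ to $g_0\infty$ covers $\alpha$. Write $g_0(z)=z_++\nu/(z-z_-)$. In the complete structure, the vertical rays over $z_\pm$ cover the two distinct ends of $\alpha$. So there $z_+-z_-=d_1+d_2\tau_0$ with $d=(d_1,d_2)\notin\mathbb Z^2$.

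Let $g=h_wg_0$, where $\Lambda w$ stays in a compact subset of $\{|\operatorname{Im}\eta|<\pi\}\setminus\{0\}$. Then $|h_w(z_+)-z_-|\asymp n$. The fixed points of $g$ are
$$\xi_+=h_w(z_+)+O(1/n),\qquad \xi_-=z_-+O(1/n).$$
Also $|g'(\xi_+)|\asymp n^{-2}$, so $g$ has length $2\log n+O(1)$.

A fundamental segment of its axis runs between the isometric spheres of $g$ and $g^{-1}$. Below any fixed height, its two ends project to arcs converging to the two halves of $\alpha$. The rest lies in $V$, by convexity. This gives property 1 for $u'$ near $0$.

The parameters $(a,b)$ of the axis are determined by
$$\eta_{a,b}(1)=\zeta:=\log\frac{\xi_+-z_*}{\xi_--z_*}=\Lambda w+u(z_+-z_-)+O(n^{-2}).\tag{4}$$

**The choice of $w$.** Work at $u'=0$. There $n\Lambda=\Lambda_\infty+O(1/n)$, with $\Lambda_\infty(x,y)=2\pi i(x+y\tau_0)$. Write the first coordinate of $\Lambda^{-1}(h+i\theta)$ as $n(\kappa_1h+\kappa_2\theta)$, so that $\kappa_i=\kappa_i^\infty+O(1/n)$.

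Choose a nonzero real multiple $a_0+ib_0$ of $i\tau_0$ with $|a_0|<1$. Then $a_0b_0\ne0$ and $\kappa_1^\infty a_0+\kappa_2^\infty b_0=0$. Choose the sign so that $\kappa_1^\infty a_0>0$.

The direction of $e=\Lambda_\infty^{-1}\eta'_{a_0,b_0}(1)$ varies with the size of the multiple. Choose the size so that
$$(d+\mathbb Re)\cap\mathbb Z^2=\emptyset.\tag{5}$$

The lattice $\Lambda\mathbb Z^2$ is $O(1/n)$-dense. By (4), for any fixed $K$ we can choose $w$ with
$$(a,b)=\big(a_0(1+K/n),\,b_0\big)+O(1/n),$$
where the implied constant is independent of $K$. Write $Q(r)=(x(r),y(r))$. For a large fixed $K$ we have $1<x'(0)=O(1)$, and
$$x'(r)=x'(0)+2nr^2\Big(\frac{\kappa_1a^3}{1-a^2r^2}-\frac{\kappa_2b^3}{1+b^2r^2}\Big).$$
The bracket is positive and bounded away from zero, so $x$ increases.

As $r\to0$ and $n\to\infty$, we have $x=O(r)+(A+o(1))nr^3$ and $y=(A'+o(1))nr$, with $A>0$ and $A'\neq0$. Hence $y_j\sim A'(j/A)^{1/3}n^{2/3}$ for $j=1,2$. This gives property 3. Property 2 holds with limit $\Lambda_\infty^{-1}\eta_{a_0,b_0}$. Both persist when $u'$ is small enough in terms of $n$.

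**Simplicity.** Suppose that, at $u'=0$, some $k=Q(r)$ with $0<r\le1$ is a lattice point. By (1), it can lie on the position curve for a nearby $u'$ only if the holomorphic function
$$f_k(u')=\frac{\sinh(\Lambda k/2)}{\sinh(\zeta/2)}$$
is real there. We claim that for large $n$ no such $f_k$ is constant.

Suppose one is. Its value is nonzero. By Rouché's theorem, the image of $\tau_n$ contains a fixed disc about $\tau_0$. By (4), on that disc the function
$$\tau\mapsto\frac{\sinh(\Lambda k/2)}{\sinh(\Lambda w/2)}$$
equals a constant times $1+O(1/n)$. By Cauchy's estimate, its logarithmic derivative at $\tau_n(0)$ is $O(1/n)$.

Direct differentiation gives $\partial_\tau(\Lambda k)=\kappa\operatorname{Re}(\Lambda k)$, where $\kappa$ is independent of $k$ and $|\kappa|=1/|\operatorname{Im}\tau|$. So, with $\Psi(\eta)=\operatorname{Re}(\eta)\coth(\eta/2)$,
$$\Psi(\eta_{a,b}(r))=\Psi(\eta_{a,b}(1))+O(1/n).$$
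Multiply by $a+ib$ and take real parts. By (1),
$$\operatorname{artanh}a-\frac{\operatorname{artanh}(ar)}{r}=O(1/n).$$
The power series shows that the left side has absolute value at least $|a|^3(1-r)/3$. Hence $1-r=O(1/n)$.

Now $Q(1)-w\to d$ by (4), and $Q'(1)/n\to e$. So the lattice point $k-w$ stays bounded and approaches the line $d+\mathbb Re$. For large $n$ this contradicts (5), which proves the claim.

Fix a large $n$. There are finitely many functions $f_k$. They are all nonreal on some small open sector with vertex $u'=0$. The parameters of long fillings of the second cusp approach $0$ from a dense set of directions, so infinitely many lie in this sector. For those close enough to $0$, the position curve contains no lattice point other than its initial point. Then $\gamma$ is simple. ∎

### 4.3 Curves on the twice-punctured torus

Identify all the surfaces $S_{Q(r)}$ with $S$, and parametrize $Q$ by $x$.

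For an integer $j$ and $|x-j|<1$, let $c_j$ be the vertical circle with horizontal coordinate $(x-j+1)/2$. It misses both punctures throughout this interval, so it defines one isotopy class on $S$. The curves $c_j$ and $c_{j+1}$ are disjoint. In the four-holed sphere $S\setminus c_{j+1}$, the curves $c_j$ and $c_{j+2}$ are distinct and meet twice.

Let $J$ be the integer nearest to $x(r_V)$, and put
$$c=c_1,\qquad \beta=c_J,\qquad W=S\setminus c.$$
On $\partial V$, the curve $\beta$ is vertical and stays a definite distance from the punctures. By property 1, *as a curve on $\partial E$, it belongs to a finite set independent of $n$.*

We also use two arcs joining the punctures.

- Let $\sigma_0$ be the straight segment from $0$ to $Q$, for $0<x\le1$. The arc $\gamma\cap V$ is parallel to $\sigma_0$ across a disc in $V$.
- Let $\sigma_2$ be the straight segment from $Q$ to $(2,\lfloor y_2\rfloor)$, for $1\le x\le3$. It misses $c_2$ and meets $c_3$ once.

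Each of them meets $c$ once.

**Lemma 5.** *The distance from $c$ to $\beta$ in the curve graph of $S$ is $\gtrsim n^{2/3}$.*

*Proof.* **Windows.** On $Q([1/3,2/3])$ the curvature is comparable to $1/n$. There are $\asymp n^{2/3}$ primitive vectors $v$ with $n^{1/3}\le|v|\le2n^{1/3}$ that point in a tangent direction of this subarc. Their directions differ by $\gtrsim n^{-2/3}$, so their points of tangency are $\gtrsim n^{1/3}$ apart.

Lattice lines of direction $v$ are $1/|v|$ apart, and lattice points on them are $|v|$ apart. So there are lattice points on both sides of $Q$ within tangential distance $O(n^{1/3})$ and normal distance $O(n^{-1/3})$ of the point of tangency. The segment joining two such points crosses $Q$ once, by convexity. Call its primitive subsegment that contains the crossing a *window*.

Any line meets $O(1)$ windows. Indeed, windows lie within $O(n^{-1/3})$ of $Q$. On the other hand, if three points of the subarc are mutually at least $Kn^{1/3}$ apart, the middle one is $\gtrsim K^2n^{-1/3}$ from the chord through the other two.

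**Lines associated with a curve.** Let $\mathbb D$ be the universal cover of $\mathbb R^2\setminus\mathbb Z^2$. Its cusps lie over lattice points. Lift $Q$ to a path $\tilde Q$ starting at a cusp. Pushing the puncture identifies $S$ with $S_q$, canonically up to isotopy, for every $\tilde q\in\mathbb D$ lying over $q$.

For a nonseparating curve $b\subset S$, take all paths from $q$ to $p$ that meet $b$ at most once, and lift them starting at $\tilde q$. Let $\Xi(b)$ be the set of cusps where they end. This set does not depend on $\tilde q$, because pushing $q$ lifts to an isotopy of $\mathbb D$ that fixes the cusps.

For a suitable $\tilde q$ the curve $b$ is straight: straighten it in the once-punctured torus, dragging $q$ along. The paths defining $\Xi(b)$ then project into a closed strip spanned by five consecutive parallel lattice lines. A window has lattice endpoints, so if it misses these five lines it misses the strip. In that case $\Xi(b)$ lies strictly on one side of each lift of the window.

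**Counting.** Take a geodesic from $c$ to $\beta$ in the curve graph, and let $b_0,\dots,b_m$ be its nonseparating vertices in order. Separating curves on $S$ are never adjacent. So $b_i$ and $b_{i+1}$ are either disjoint, or both disjoint from a curve bounding a twice-punctured disc. In either case $\Xi(b_i)\cap\Xi(b_{i+1})\ne\emptyset$.

The set $\Xi(c)$ contains the initial cusp of $\tilde Q$, by way of $\sigma_0$. The set $\Xi(\beta)$ contains the cusp reached from the end of $\tilde Q$ by a segment to a nearest lattice point. Each window has a lift that crosses $\tilde Q$ and separates these two cusps. Hence each window meets one of the $5(m+1)$ lines associated with the $b_i$. It follows that $m\gtrsim n^{2/3}$. ∎

Next we compute the twisting about $c$. Give $S$ a hyperbolic metric and use geodesic representatives. Fix a lift $\tilde c$ to the universal cover of $S$, and label its sides $\pm$.

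Let $e$ be an essential arc of $W$ starting on $c$, and let $\tilde e$ be a lift starting on $\tilde c$. Let $\operatorname{pos}(\tilde e)\in\mathbb R$ be the foot on $\tilde c$ of its orthogeodesic representative, measured in units of the length of $c$.

A crossing of $c$ by a curve or arc $b$ determines two such lifts $\tilde e^\pm$, one on each side. Put
$$\operatorname{tw}(b)=\operatorname{pos}(\tilde e^+)-\operatorname{pos}(\tilde e^-).$$
Up to $O(1)$, this is the usual coordinate of the annular projection to $c$ [MM, §2.4]. In particular, for simple $b$ it is independent of the crossing up to $O(1)$. Let $\sigma_i^\pm$ be the two halves of $\sigma_i$ cut along $c$.

**Lemma 6.**

(i) *The arc $\sigma_0^\pm$, and every arc of $\beta\cap W$ starting on side $\pm$ of $c$, can be isotoped in $W$ to be disjoint from $\sigma_2^\pm$.*

(ii) $|\operatorname{tw}(\beta)-\operatorname{tw}(\sigma_0)|=|y_2-2y_1|+O(1)$.

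*Proof.* At $x=1$ both punctures lie on one vertical circle. Cutting along it gives an annulus with core $c$. The arcs $\sigma_0$ and $\sigma_2$ cross this annulus with slopes $y_1$ and $\lfloor y_2\rfloor-y_1$. This proves the assertion about $\sigma_0^\pm$, and gives
$$|\operatorname{tw}(\sigma_2)-\operatorname{tw}(\sigma_0)|=|y_2-2y_1|+O(1).$$

We claim that for $1\le j\le J-2$, some arc $\omega_j$ of $\beta\setminus c_j$ cuts off from $S\setminus c_j$ a bigon that contains only the puncture $q$ and misses $c_{j+1}$. For $j=J-2$ this holds because $c_{J-2}$ and $c_J$ meet twice in a four-holed sphere.

Assume the claim for $j+1$. An essential arc in a four-holed sphere misses exactly one nonperipheral essential curve. For $\omega_{j+1}$ that curve is $c_{j+2}$, so $c_j$ enters the bigon. Each arc of $c_j$ in the bigon has both ends on $\omega_{j+1}$. By minimal position, it cuts off a smaller bigon containing $q$. The innermost one proves the claim for $j$.

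The arc $\omega_1$ surrounds the half of $\sigma_2$ that ends at $q$. So every arc of $\beta\cap W$ can be made disjoint from that half.

Now regard the two sides of $c$ as punctures of $W$. The complement of that half is a disc with two punctures: $p$, and the other side $c'$ of $c$. The other half of $\sigma_2$ is the unique arc joining them in this disc. An arc of $\beta\cap W$ starting at $c'$ either runs to the boundary of the disc or is a loop around $p$. In both cases it misses an arc from $c'$ to $p$. This proves (i).

The arc $\omega_2$ crosses $c$ and misses $c_3$. Take a lift of $\beta$ that crosses $\tilde c$ along a lift of $\omega_2$. Every lift of $c_3$ crossing $\tilde c$ stays in the lift of $S\setminus c_2$ containing $\tilde c$, and so misses this lift of $\beta$. Thus $\operatorname{tw}(\beta)=\operatorname{tw}(c_3)+O(1)$. Since $c_3$ meets $\sigma_2$ once, $\operatorname{tw}(c_3)=\operatorname{tw}(\sigma_2)+O(1)$. This proves (ii). ∎

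### 4.4 Drilling one more curve

The surface $S$ compresses in $M\setminus\gamma$, so (F5) does not apply there. We therefore drill $c$, and afterwards show that filling it back in loses at most a constant factor of the volume.

Let $H$ be the exterior of $\gamma\cap V$ in $V$, a handlebody of genus two. Put
$$N=E\cup_WH.$$
This is the exterior in $M$ of $\gamma$, $c$ and the core of the second filling.

**Lemma 7.** *$N$ is hyperbolic, $\pi_1E$ injects into $\pi_1N$, and $\beta$ has translation length $O(1)$ in $N$. Moreover $\operatorname{vol}N\gtrsim n^{2/3}$.*

*Proof.* The disc between $\gamma\cap V$ and $\sigma_0$ meets $c$ once and a meridian of $\gamma$ once. So both curves are primitive in $\pi_1H$.

We check that $W$ is incompressible in $H$. A simple curve in $W$ that is essential in $\partial V$ is vertical. It is nontrivial in $H_1(V)$, since the meridian of $V$ is $(n,1)$. Apart from the meridians of $\gamma$, every other essential curve of $W$ surrounds an arc $\sigma$ from $p$ to $q$ that misses $c$. If such a curve bounded a disc in $H$, the loop $\sigma\cup\sigma_0$ would be null-homotopic in $V$. Its algebraic intersection number with $c$ would then be divisible by $n$. But that number is $\pm1$.

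Hence $N$ is irreducible and $\pi_1N=\pi_1E*_{\pi_1W}\pi_1H$.

Let an incompressible torus meet $W$ minimally. If it misses $W$, it is parallel to $T'$. Otherwise, by Lemma 3 and minimality, each of its annuli in $E$ is parallel across the boundary annulus around $c$ or around $\alpha$. So all the intersection curves are peripheral in $W$.

An annulus in $H$ cannot join $c$ to a meridian of $\gamma$, by homology in $V$. An annulus joining two copies of the same one of these curves is boundary-parallel, by primitivity. So the torus can be isotoped into a collar of $\partial N$. Thus $N$ is atoroidal. It is not Seifert fibered, since it has a hyperbolic filling. Therefore it is hyperbolic.

By (F4), and since $\beta$ lies in a fixed finite set, its translation length is bounded independently of $n$. The curve $c$ is parabolic. By (F5) and Lemma 5, there are $\gtrsim n^{2/3}$ distinct simple curves on $S$ that cross $c$ and have translation length at most a fixed $B$.

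By $(**)$, each nontrivial power of such a curve fixes exactly one vertex of the Bass–Serre tree of the amalgam. So any conjugacy between such powers takes place in $\pi_1E$, and then, by $(**)$ again, in $\pi_1S$. These curves therefore have cyclic centralizers and determine distinct primitive closed geodesics of $N$.

Finally, the number of primitive closed geodesics of length at most $B$ is $O_B(\operatorname{vol}N)$. Each is either the core of a Margulis tube or meets the thick part. There are $O(\operatorname{vol}N)$ tubes, the thick part has a net of $O(\operatorname{vol}N)$ points, and each net point is the base of boundedly many geodesic loops of bounded length. ∎

**Lemma 8.** *On the maximal cusp of $N$ around $c$, the meridian $\mu$ of $c$ has length at least $|y_2-2y_1|-O(1)$.*

*Proof.* Lift this cusp to the horoball above height $1$ in the upper half-space. Let $\lambda,\mu\in\mathbb C$ be the translations given by $c\subset S$ and by the meridian. By maximality, $|\lambda|\ge1$.

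Use the injection $\pi_1S\subset\pi_1E\subset\pi_1N$. The far end of each lifted arc $\tilde e$ as above determines a parabolic point $\xi(\tilde e)\in\mathbb C$. Distinct ends give distinct points, because their stabilizers in $\pi_1S$ do not commute. The number
$$\Phi(e)=\xi(\tilde e)-\operatorname{pos}(\tilde e)\,\lambda$$
does not depend on the lift.

*Claim 1. We have $|\lambda|\le4\pi$. If $e,e'$ are disjoint simple arcs starting on the same side of $c$, then $|\Phi(e)-\Phi(e')|\le8\pi$.*

Extend $e,e'$ to an ideal triangulation of $W$ and straighten it in $N$. This gives a complete hyperbolic surface of area $4\pi$ with a 1-Lipschitz map to $N$. Let $\ell$ be the sum, over one period, of the Euclidean distances between the far endpoints of consecutive edges at $\infty$.

In the universal cover of this surface, take the horodisc whose boundary has length $\ell$ per period. Far out, the map preserves height. Since it is 1-Lipschitz, it sends the whole horodisc into our horoball. So the translates of the horodisc have disjoint interiors, and its quotient embeds. That quotient has area $\ell$, so $\ell\le4\pi$. Choosing lifts of $e,e'$ within one period proves the claim.

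*Claim 2. At some crossing of $\beta$ with $c$, we have $|\xi(\tilde e^+)-\xi(\tilde e^-)|=O(1)$.*

A lift of $\beta$ crosses a periodic sequence of lifts of $c$. These give horoballs $B_i$ with disjoint interiors. Let $o_i$ be the midpoint of the common perpendicular of $B_i$ and $B_{i+1}$.

Suppose the quantity in the claim is at least $D$ at every crossing. When $B_i$ is normalized as above, $o_{i-1}$ and $o_i$ have height at most $1$ and horizontal distance at least $D$. So the segment joining them has length at least $2\log D$, and makes angles $O(1/D)$ with the upward vertical at its ends.

For large $D$, the broken geodesic through the points $o_i$ thus has long sides and angles close to $\pi$. Hence $\beta$ has translation length at least $2\log D-O(1)$. By Lemma 7, $D=O(1)$. This proves Claim 2.

Now consider $\sigma_0$. When it passes $c$ on the $H$ side, it is homotopic into the cusp of $\gamma$, so both ends of its lift go to the same parabolic point. Passing $c$ on the $E$ side instead changes the path by a meridian of $c$. Therefore
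$$\pm\mu=\xi(\tilde\sigma_0^+)-\xi(\tilde\sigma_0^-)=\Phi(\sigma_0^+)-\Phi(\sigma_0^-)+\operatorname{tw}(\sigma_0)\lambda.$$
At the crossing given by Claim 2,
$$O(1)=\Phi(e^+)-\Phi(e^-)+\operatorname{tw}(\beta)\lambda.$$
By Claim 1 and Lemma 6(i), $|\Phi(e^\pm)-\Phi(\sigma_0^\pm)|\le16\pi$. Subtract the two equations, and apply Lemma 6(ii) and $1\le|\lambda|\le4\pi$. ∎

### 4.5 Proof of Theorem B

Fix a large $n$. As $s'\to\infty$, the position curves converge. The gluing of $H$ to $E$ then depends only on the side on which $Q$ passes each of finitely many lattice points. After passing to a subsequence, $N$ is therefore independent of $s'$.

The manifold $M\setminus\gamma$ is the filling of $N$ along $\mu$ and $s'$. By Lemma 8 and property 3, $\mu$ has length greater than $4\pi$ on an embedded cusp neighborhood. Fix a disjoint neighborhood of the cusp $T'$, and take $s'$ of length greater than $4\pi$ on it. By (F3) and Lemma 7,
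$$\operatorname{vol}(M\setminus\gamma)\ge(3/4)^{3/2}\operatorname{vol}N\gtrsim n^{2/3}.$$
On the other hand, $\operatorname{vol}M<\operatorname{vol}M_0<3.67$, and $\gamma$ has length $2\log n+O(1)$. Taking $n\asymp e^{L/2}$ proves Theorem B for all large $L$.

For small $L$, use the cores of the $(n,1)$-fillings of the figure-eight knot complement. Their lengths satisfy $\ell_n\asymp n^{-2}$, and $\Delta\sim\pi\ell_n/2$ [NZ]. One fixed such example covers the remaining compact range of $L$. ∎
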